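\documentclass[draftcls,onecolumn]{IEEEtran}
\usepackage{amsmath,amssymb,cite}
\newtheorem{definition}{Definition}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newtheorem{corollary}{Corollary}
\newcommand{\E}{\mathbb{E}}
\newcommand{\I}{\mathbb{I}}
\newcommand{\err}{\mathcal{E}}
\allowdisplaybreaks

\begin{document}

\title{No Computable Outer Bound on the Admissible Source Region for Broadcast Channels Is Tight}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
A new outer bound on the admissible source region is established for a class of correlated sources and semi-deterministic broadcast channels. It shows that permuting the source symbols, together with binning, is optimal to within a constant number of bits per symbol. On suitable members of the class, this bound improves on any given computable outer bound, including the two bounds of Khezeli and Chen, by an arbitrarily large number of bits. It also yields a reduction from the halting problem to admissibility. Hence the admissible source region of the two-receiver discrete memoryless broadcast channel has no computable characterization, even for channels whose capacity region has a single-letter formula.
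\end{abstract}

\section{Introduction}\label{sec:intro}

Consider an i.i.d. process $\{(S_1(t),S_2(t))\}_{t=1}^\infty$ with marginal distribution $p_{(S_1,S_2)}$ and a discrete memoryless broadcast channel $p_{Y_1,Y_2|X}$. All alphabets are finite. An encoder observes $(S^m_1,S^m_2)$ and selects an input block $X^{m'}$. Receiver $i$ forms an estimate $\hat S^m_i$ of $S^m_i$ from $Y^{m'}_i$, $i=1,2$.

\begin{definition}\label{def:adm}
The source is \emph{admissible} for the channel under bandwidth expansion constraint $\kappa$ if, for each $\epsilon>0$, some code with $m'\leq(\kappa+\epsilon)m$ satisfies
\begin{align*}
\frac1m\sum_{t=1}^m\Pr(\hat S_i(t)\neq S_i(t))\leq\epsilon,\quad i=1,2.
\end{align*}
The admissible sources form the \emph{admissible source region}. The least $\kappa$ for which a given source is admissible is denoted by $\kappa^*$. When $\kappa$ is not mentioned, it equals $1$.
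\end{definition}

Remark: Our coding schemes have vanishing block error probability, so all results hold under that criterion as well.

The classical inner bound is due to Han and Costa \cite{HC87,KN09}. Outer bounds were given by Gohari and Anantharam \cite{GA14} and by Kramer, Liang, and Shamai \cite{KLS09}. Khezeli and Chen \cite{KC15} obtained two further bounds by comparing the physical channel with a virtual channel induced by the source. The first \cite[Theorem 3]{KC15} is computable and strictly improves the Gohari-Anantharam bound. The second \cite[Theorem 6]{KC15} compares capacity regions, and is tight when the sources are conditionally independent given their common part. The method was developed further in \cite{KC16} and by Yu, Li, and Li \cite{YLL18}, who also place auxiliary variables at the receivers. For independent messages, the converse has been strengthened by means of auxiliary receivers \cite{GN22}, and Marton's inner bound has recently been shown to be suboptimal \cite{HLL26}.

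The natural goal of this line of work is a computable outer bound that is tight. We ask very little of ``computable.''

\begin{definition}\label{def:eff}
An outer bound is \emph{effective} on a class of source-channel pairs with rational probabilities if there is an algorithm that, given a pair in the class, halts if and only if the pair violates the bound.
\end{definition}

In this paper we prove an outer bound of a different kind (Theorem \ref{thm:outer}). It applies to a class of pairs built from two graphs, and it compares an arbitrary code with an uncoded one. From it we deduce that admissibility is undecidable (Theorem \ref{thm:undec}), and that every effective outer bound is strictly weaker than Theorem \ref{thm:outer} on some pair in the class (Corollary \ref{cor:beat}). The goal above is therefore unattainable.

Undecidability is known for network coding \cite{Li22,KY22}, where the number of terminals is unbounded, and uncomputability is known for channels with memory \cite{BSP20}. We are not aware of an earlier result of this type for a memoryless system with one transmitter and two receivers. Our source of hardness is the refutation of the Aldous-Lyons conjecture by Bowen, Chapman, Lubotzky, and Vidick \cite{BCLV,BCV}.

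Section \ref{sec:versus} describes the approach, and Section \ref{sec:review} reviews two results that we need. The outer bound is presented in Section \ref{sec:outer} and compared with effective bounds in Section \ref{sec:eff}. Section \ref{sec:conclusion} concludes. The longer proofs are in the appendices.

\section{Source Coordinates versus Channel Coordinates}\label{sec:versus}

Let $S_1$ be uniform over a set $\mathcal{A}$, and let $S_2$ be arbitrarily correlated with it. Given a channel $p_{Z|X_a}$ with input alphabet $\mathcal{A}$ and a positive integer $R$, let $W_R$ be the broadcast channel
\begin{align*}
X=(X_a,X_b)\in\mathcal{A}\times\{0,1\}^R,\qquad Y_1=X_a,\qquad Y_2=(Z,X_b).
\end{align*}
Thus $W_R$ is a degraded broadcast channel together with a private $R$-bit link to the weaker receiver. Without the link, admissibility has a single-letter characterization \cite[Theorem 4]{KLS09}, \cite[Corollary 5]{KC15}.

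Receiver 1 has no capacity to spare, so $X^m_a$ must essentially be a bijective image of $S^m_1$. The encoder's only freedom is to choose the bijection that makes $Z^m$ most useful to receiver 2. With entropies in bits and $X_a$ uniform, define
\begin{align*}
h=H(S_1,S_2)-I(X_a;Z),\qquad\Lambda=\sup_{m,f}\frac1mH(S^m_1|S^m_2,Z^m),
\end{align*}
where $f$ ranges over the bijections of $\mathcal{A}^m$ and $X^m_a=f(S^m_1)$. The next lemma is proved in Appendix \ref{app:multi}.

\begin{lemma}\label{lem:multi}
The source is admissible for $W_R$ if and only if $R\geq h-\Lambda$.
\end{lemma}

We shall design the source and the channel at two scales. The dominant part consists of erasures, and it penalizes every bijection that is far from a permutation of coordinates. A weak perturbation then rewards the permutations that have many short cycles in a certain graph. The main difficulty is to show that the penalty is \emph{linear} in the distance from a permutation. Only then can no code profit from the perturbation by ceasing to be a permutation.

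\section{Review of Results on Boolean Functions and Permutations}\label{sec:review}

Write $[N]=\{1,\dots,N\}$. A \emph{$p$-random set} contains each index independently with probability $p$. The following is the biased version \cite{KS04,Nayar} of the Friedgut-Kalai-Naor theorem \cite{FKN02}.

\begin{proposition}\label{prop:fkn}
There is an absolute constant $C$ with the following property. Let $B\subseteq[N]$ be $\frac13$-random, and let $g(B)\in\{0,1\}$ have Fourier weight $\delta$ above level one. Then $g$ agrees, except with probability at most $C\delta$, with a Boolean function of at most one coordinate.
\end{proposition}

We use it through an argument of Alon, Dinur, Friedgut, and Sudakov \cite{ADFS04}.

\begin{lemma}\label{lem:three}
Assign each index of $[N]$ independently and uniformly to one of $B_1,B_2,B_3$. Let $g$ be Boolean and $\delta=\E(g(B_1)+g(B_2)+g(B_3)-1)^2$. Then some $q\in[N]$ satisfies $\Pr(g(B_1)\neq\I(q\in B_1))\leq C'\delta$, where $C'$ is absolute.
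\end{lemma}
\begin{IEEEproof}
The indicators of $q\in B_1$ and $q\in B_2$ have correlation $-\frac12$. Hence
\begin{align*}
\delta=(3\E g-1)^2+3\sum_{S\neq\emptyset}\big(1+2(-\tfrac12)^{|S|}\big)\hat g(S)^2,
\end{align*}
and the weight above level one is at most $\frac49\delta$. Apply Proposition \ref{prop:fkn}. If $\delta$ is below a small absolute constant, the mean of $g$ excludes every function of at most one coordinate except those of the form $\I(q\in B_1)$. For larger $\delta$ the claim is trivial.
\end{IEEEproof}

Next, let $w_1,\dots,w_k$ be words in finitely many generators $g_1,g_2,\dots$ and their inverses, and let $\mathcal{D}\subseteq\{0,1\}^k$. When the generators are interpreted as permutations of $[m]$, call $y\in[m]$ \emph{accepted} if $(\I(w_iy=y))_{i=1}^k\in\mathcal{D}$, and \emph{rejected} otherwise.

\begin{proposition}[{\cite[Theorems 7.3 and 7.4, Corollary 7.5]{BCLV}, \cite{BCV}}]\label{prop:al}
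There is an algorithm that maps a Turing machine $\mathcal{M}$ to $w_1,\dots,w_k$, $\mathcal{D}$, and a rational $\lambda>0$ such that the following hold.
\begin{enumerate}
\item If $\mathcal{M}$ halts, then for some $m$ and some permutations of $[m]$ every point is accepted.
\item Otherwise, for every $m$ and all permutations of $[m]$, at least $\lambda m$ points are rejected.
\end{enumerate}
\end{proposition}

Remark: A subgroup test in \cite{BCLV} is a distribution on finitely many such conditions. We have replaced it by the conjunction of those in its support, which preserves both statements.

\section{Comparison with Uncoded Transmission}\label{sec:outer}

\subsection{Graphical Pairs}

Let $\Sigma=\mathbb{F}_2^{2L}$ and $\mathcal{A}=\Sigma^n$. Let $G_1,G_2$ be graphs on $[n]$ with degrees at most $d$, in which every edge carries a probability not exceeding $\zeta$. We require $d\sqrt\zeta\leq\eta_0$, where $\eta_0>0$ is an absolute constant fixed in Appendix \ref{app:uncoded}. All random choices in the next definition are independent.

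\begin{definition}
The \emph{graphical pair} determined by $(G_1,G_2,L,R)$ consists of the following source and channel.
\begin{itemize}
\item $S_1=(u_1,\dots,u_n)$ is uniform over $\Sigma^n$. Each index $j$ receives a uniformly random full-rank binary $L\times2L$ matrix $M_j$, and is \emph{disclosed}, \emph{hashed}, or \emph{erased} with probabilities $\frac14,\frac14,\frac12$. Each edge of $G_1$ is \emph{open} with its probability. The variable $S_2$ lists these choices, $u_j$ for disclosed $j$, $M_ju_j$ for hashed $j$, and $u_j+u_{j'}$ for open edges $\{j,j'\}$.
\item The channel is $W_R$ with $X_a=(x_1,\dots,x_n)$. Each index $q$ is disclosed with probability $\frac23$, and each edge of $G_2$ is open with its probability. The output $Z$ lists these choices, $x_q$ for disclosed $q$, and $x_q+x_{q'}$ for open edges $\{q,q'\}$.
\end{itemize}
\end{definition}

A block of length $m$ has $N=mn$ symbols, on which lie $m$ disjoint copies of $G_i$, denoted by $G^m_i$. For a permutation $\pi$ of $[N]$, let $G_\pi$ be the multigraph on $[N]$ formed by the edges of $G^m_1$ (\emph{red}) and the preimages under $\pi$ of the edges of $G^m_2$ (\emph{blue}). Open each edge independently with its probability, and call the components of the open subgraph \emph{clusters}. Define
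\begin{align*}
\phi(k)=6^{-k}\Big(1+\frac k4\Big),\qquad\Psi(\pi)=\E\sum_{\text{clusters }\mathcal{C}}\phi(|\mathcal{C}|),\qquad\Psi^*=\sup_{m,\pi}\frac{\Psi(\pi)}m.
\end{align*}
Note that $\Psi^*$ does not depend on $L$.

\subsection{A New Outer Bound}

The following lemma, proved in Appendices \ref{app:matching} and \ref{app:uncoded}, says that no bijection is substantially better than the best uncoded map $x_{\pi(j)}=u_j$.

\begin{lemma}\label{lem:uncoded}
There is an absolute constant $C_0$ such that every graphical pair satisfies
\begin{align*}
2L\Psi^*\leq\Lambda\leq2L\Psi^*+C_0n.
\end{align*}
\end{lemma}

Together with Lemma \ref{lem:multi}, it gives the outer bound.

\begin{theorem}\label{thm:outer}
If the source of a graphical pair is admissible for $W_R$, then
\begin{align}
R\geq H(S_1,S_2)-I(X_a;Z)-2L\Psi^*-C_0n.\label{eq:outer}
\end{align}
Conversely, the source is admissible if (\ref{eq:outer}) holds without the term $C_0n$.
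\end{theorem}

Remark: The gap is $C_0$ bits for each symbol of $2L$ bits, whatever the graphs and the value of $L$.

\section{Comparison with Effective Outer Bounds}\label{sec:eff}

\subsection{Undecidability of the Admissibility Problem}

The quantity $\Psi^*$ can express the problem in Proposition \ref{prop:al}. This is shown in Appendix \ref{app:reduction}.

\begin{lemma}\label{lem:reduction}
There is an algorithm that maps a Turing machine $\mathcal{M}$ to graphs $G_1,G_2$ as above, with rational edge probabilities, and to rationals $\psi_0<\psi_1$, such that $\Psi^*\geq\psi_1$ if $\mathcal{M}$ halts and $\Psi^*\leq\psi_0$ otherwise.
\end{lemma}

\begin{theorem}\label{thm:undec}
There is an algorithm that maps a Turing machine $\mathcal{M}$ and an integer $k\geq0$ to a graphical pair with rational probabilities such that the following hold.
\begin{enumerate}
\item If $\mathcal{M}$ halts, the source is admissible for $W_R$.
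\item Otherwise, (\ref{eq:outer}) fails even with $R+k$ in place of $R$, so the source is not admissible for $W_{R+k}$.
\end{enumerate}
\end{theorem}
\begin{IEEEproof}
Apply Lemma \ref{lem:reduction}, and choose $L>2\psi_1$ with $2L(\psi_1-\psi_0)>C_0n+k+2$. The number $h$ can be computed to any accuracy, so we can find an integer $R$ with
\begin{align*}
h-2L\psi_1\leq R\leq h-2L\psi_1+2.
\end{align*}
It is positive because $h\geq H(M_1)\geq L^2$. If $\mathcal{M}$ halts, then $R\geq h-2L\Psi^*$. Otherwise $R+k<h-2L\psi_0-C_0n\leq h-2L\Psi^*-C_0n$. Now invoke Theorem \ref{thm:outer}.
\end{IEEEproof}

\begin{corollary}\label{cor:kappa}
No algorithm, given a source and a semi-deterministic broadcast channel with rational probabilities, outputs a sequence of lower bounds converging to $\kappa^*$. In particular, $\kappa^*$ cannot be computed to prescribed accuracy.
\end{corollary}
\begin{IEEEproof}
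In Theorem \ref{thm:undec}, $\kappa^*>1$ if and only if $\mathcal{M}$ does not halt. Such an algorithm would therefore enumerate the machines that do not halt.
\end{IEEEproof}

\subsection{Application to the Existing Outer Bounds}

\begin{corollary}\label{cor:beat}
Given an outer bound that is effective on graphical pairs and an integer $k\geq0$, one can compute a graphical pair that satisfies this bound but violates (\ref{eq:outer}) even when the link is enlarged by $k$ bits.
\end{corollary}
\begin{IEEEproof}
By Kleene's recursion theorem, one can construct a machine $\mathcal{M}$ that computes the pair assigned to $(\mathcal{M},k)$ by Theorem \ref{thm:undec} and then runs the algorithm of Definition \ref{def:eff} on it. If $\mathcal{M}$ halted, an admissible pair would violate an outer bound. So $\mathcal{M}$ does not halt, which gives both assertions.
\end{IEEEproof}

Corollary \ref{cor:beat} applies to both bounds of Khezeli and Chen, and to their intersection.
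\begin{itemize}
\item The condition in \cite[Theorem 3]{KC15} says that a max-min-max of a computable continuous function, over simplices of known dimensions, is nonnegative. This number can be computed to any accuracy, so a violation is eventually detected.
\item The condition in \cite[Theorem 6]{KC15} says that a computable compact set lies in the capacity region of the channel. Since $W_R$ is semi-deterministic, its capacity region is Marton's region \cite{GP80}, which is computable \cite{GA12}. Again a violation is eventually detected.
\end{itemize}
The first argument covers any finite system of non-strict information inequalities whose auxiliary variables have computable cardinality bounds, for any pattern of quantifiers and any number of letters or auxiliary receivers. A bound stated without cardinality bounds, such as those of \cite{KLS09,YLL18}, is either not tight or has no effective form. Formulas that quantify over unbounded alphabets, as in \cite{Li21}, are not excluded.

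Lossless transmission is a special case of the lossy source broadcast problem. Consequently, no effective necessary condition for that problem is sufficient either.

\section{Conclusion}\label{sec:conclusion}

We have determined the admissibility threshold of graphical pairs to within a constant number of bits per symbol (Theorem \ref{thm:outer}), and deduced that the admissible source region has no computable characterization (Theorem \ref{thm:undec}). The obstruction is already present for channels whose capacity region is known, so it comes from the correlation between the sources. Our alphabets grow with the Turing machine, and we do not settle whether the problem is hard for alphabets of fixed size. Nor does the argument decide whether the capacity region for independent messages is computable.

\appendices

\section{Proof of Lemma \ref{lem:multi}}\label{app:multi}

For a bijection $f$ we have $I(S^m_1,S^m_2;Z^m)=mI(X_a;Z)$, and hence $H(S^m_2|Z^m)=mh-H(S^m_1|S^m_2,Z^m)$. Therefore
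\begin{align}
h-\Lambda=\inf_{m,f}\frac1mH(S^m_2|Z^m).\label{eq:inf}
\end{align}

Suppose that $R\geq h-\Lambda$, and choose $(m,f)$ with $H(S^m_2|Z^m)<(1+\epsilon/2)mR$. Apply $f$ to each of many blocks, and send a Slepian-Wolf bin index \cite{SW73} of the $S_2$-sequence over the link. This takes at most $1+\epsilon$ channel uses per source sample. Receiver 1 inverts $f$, and receiver 2 decodes with $Z$ as side information.

For the converse, take a code as in Definition \ref{def:adm} with $\kappa=1$, padded so that $m'\geq m$. Write $o(m)$ for a quantity bounded by $m$ times a function of $\epsilon$ that vanishes as $\epsilon\to0$. Fano's inequality and $m'-m\leq\epsilon m$ give
\begin{align*}
H(S^m_1|X^m_a)=o(m),\qquad H(S^m_2|Z^m)\leq mR+o(m).
\end{align*}
The first relation implies $H(X^m_a)=m\log|\mathcal{A}|-o(m)$ and $H(X^m_a|S^m_1)=o(m)$. In particular, $I(S^m_2;X^m_a|S^m_1)=o(m)$.

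We use Marton's transportation inequality \cite{Marton86}, in the manner of \cite{PW16}. It states that a distribution at divergence $D$ nats from a product distribution on $m$ coordinates can be coupled with it at expected Hamming distance at most $\sqrt{mD/2}$. Applied conditionally on $(S^m_1,X^m_a)$, it yields $\tilde S^m_2$ at expected distance $o(m)$ from $S^m_2$, with conditional law $\prod_tp_{S_2|S_1}$. Applied to $X^m_a$, it yields a uniform $\tilde X^m_a$, generated from $X^m_a$ alone, at expected distance $o(m)$. Both couplings are made independently of the channel noise. Let $\tilde Z(t)=Z(t)$ when $\tilde X_a(t)=X_a(t)$, and otherwise let $\tilde Z(t)$ be a fresh channel output for the input $\tilde X_a(t)$. By Fano's inequality,
\begin{align*}
H(\tilde S^m_2|\tilde Z^m)\leq H(\tilde S^m_2|S^m_2)+H(S^m_2|Z^m)+H(Z^m|\tilde Z^m)\leq mR+o(m).
\end{align*}
Now $\tilde S^m_2\leftrightarrow S^m_1\leftrightarrow\tilde X^m_a\leftrightarrow\tilde Z^m$ is a Markov chain whose middle kernel is doubly stochastic. By Birkhoff's theorem this kernel is a mixture of bijections. Conditioning on the bijection and using (\ref{eq:inf}), we get $H(\tilde S^m_2|\tilde Z^m)\geq m(h-\Lambda)$. Let $\epsilon\to0$.

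\section{A Matching Lemma}\label{app:matching}

In this appendix and the next, logarithms are to base $|\Sigma|$, so one bit is less than $1/L$ units. We write $a\lesssim b$ if $a\leq Cb$ for an absolute constant $C$, and we put $\log^+z=\max\{0,\log z\}$ and $\langle z\rangle=\min\{1,-\log z\}$.

Fix a bijection $f$ of $\Sigma^N$, let $u$ be uniform, and let $x=f(u)$. The random sets that select observed symbols are independent of $u$ and are always included in the conditioning. Let $\Omega_{p,r,t}$ be the observation, without edges, in which source indices are disclosed with probability $p$ and hashed with probability $r$, and channel indices are disclosed with probability $t$. Define the \emph{defect}
\begin{align*}
D(p,r,t)=(1-p-r/2)(1-t)N-H(u|\Omega_{p,r,t}).
\end{align*}
For a fixed $\eta\in[0,\frac1{10}]$, put
\begin{align*}
p^+=\frac{1+3\eta}4,\quad r^+=\frac{1-\eta}4,\quad t^+=\frac{2+\eta}3,\quad D^+=D(p^+,r^+,t^+),\quad\err=D^++\frac NL.
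\end{align*}

\begin{lemma}\label{lem:matching}
We have $D^+\geq0$. Let $T$ be $\frac14$-random, let $A$ be an independent $\frac23$-random set, and let $\omega=(T,u_T,A,x_A)$. There are a permutation $\pi$ of $[N]$ depending only on $u$, and a nonnegative matrix $K_\omega(j,a;q,b)$ depending only on $\omega$, with the following properties. The rows $(j,a)$ range over $T^c\times\Sigma$, the columns $(q,b)$ range over $A^c\times\Sigma$, and all row and column sums are at most $1$. Moreover, $\sum_j\E\gamma_j\lesssim\err$, where, with $q=\pi(j)$,
\begin{align*}
\gamma_j=\begin{cases}
\langle K_\omega(j,u_j;q,x_q)\rangle,&j\notin T,\ q\notin A,\\
\langle P(u_j|\omega)\rangle,&j\notin T,\ q\in A,\\
\langle P(x_q|\omega)\rangle,&j\in T,\ q\notin A,\\
0,&j\in T,\ q\in A.
\end{cases}
\end{align*}
\end{lemma}

\subsection{Elementary Inequalities}

Since $\log^+z\leq z/L$, any random variables $v,c$ and any nonnegative function $\mu$ satisfy
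\begin{align}
\E\log^+\frac{\mu(v|c)}{P(v|c)}\leq\frac1L\,\E\sum_a\mu(a|c).\label{eq:ratio}
\end{align}
Let $\iota_j(T,B)=-\log P(u_j|u_{T\setminus\{j\}},x_B)$. Taking $\mu$ to be uniform, or to be a coarser posterior, gives
\begin{align}
\E(\iota_j(T,B)-1)^+\leq\frac1L,\qquad\E(\iota_j(T',B')-\iota_j(T,B))^+\leq\frac1L\quad(T\subseteq T',\ B\subseteq B').\label{eq:mono}
\end{align}

Let $M$ be a uniformly random full-rank $L\times2L$ matrix, independent of $(v,c)$, where $v\in\Sigma$. It annihilates a given nonzero vector with probability at most $|\Sigma|^{-1/2}$. The posterior probability of the observed value of $Mv$ therefore averages over $M$ to at most $P(v|c)+|\Sigma|^{-1/2}$. Jensen's inequality gives the usual hashing bound
\begin{align}
H(Mv|M,c)\geq\E\min\{-\log P(v|c),\tfrac12\}-\tfrac1L.\label{eq:hash}
\end{align}

\subsection{Each Symbol Is Nearly Known or Nearly Uniform}

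By submodularity, the conditional entropy of a $t$-random subfamily of random variables is concave in $t$. Thus $D(p,r,\cdot)$ is concave. It vanishes at $0$ and $1$, so it is nonnegative. A nonnegative concave function $g$ on $[0,1]$ satisfies
\begin{align}
g(y)\leq\frac{g(y_0)}{\min\{y_0,1-y_0\}},\qquad-\frac{g(y)}{1-y}\leq g'(y)\leq\frac{g(y)}y,\label{eq:concave}
\end{align}
and $g(y)/y$ is nonincreasing. In particular, $D(p^+,r^+,t)\lesssim D^+$ for all $t$.

In this subsection $T_p$ is $p$-random and $A_t$ is an independent $t$-random set. Put $\Delta(p,t)=D(p,0,t)$. Then
\begin{align}
\Delta(p,t)=H(u_{T_p}|x_{A_t})-p(1-t)N=H(x_{A_t}|u_{T_p})-(1-p)tN,\label{eq:Delta}
\end{align}
so $\Delta$ is also concave in $p$. Differentiating, as in the area theorem for erasure channels \cite{MMU08}, we obtain
\begin{align}
\sum_j\E\iota_j(T_p,A_t)=(1-t)N+\partial_p\Delta(p,t).\label{eq:exit}
\end{align}

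Let $p^*=p^++r^+$. Condition each hash value in $\Omega_{p^+,r^+,t}$ on all other disclosed or hashed symbols. By the chain rule and (\ref{eq:hash}),
\begin{align*}
H(u|\Omega_{p^+,r^+,t})\leq H(u|\Omega_{p^+,0,t})-r^+\sum_j\E\min\{\iota_j(T_{p^*},A_t),\tfrac12\}+\frac NL.
\end{align*}
Let $\|\iota\|$ be the distance from $\iota\geq0$ to $\{0,1\}$, so that $\min\{\iota,\frac12\}=\frac12\iota+\frac12\|\iota\|-(\iota-1)^+$. With (\ref{eq:mono}) and (\ref{eq:exit}), this yields
\begin{align*}
D(p^+,r^+,t)\geq\Delta(p^+,t)+\frac{r^+}2\partial_p\Delta(p^*,t)+\frac{r^+}2\sum_j\E\|\iota_j(T_{p^*},A_t)\|-\frac{2N}L.
\end{align*}
We have $r^+=(1-p^*)/2$ and $p^*\leq2p^+$. Hence the second term on the right is at least $-\frac14\Delta(p^*,t)\geq-\frac12\Delta(p^+,t)$. It follows that $\Delta(p^+,t)$ and the last sum are both $\lesssim\err$. By (\ref{eq:concave}), for all $t$,
\begin{align}
\Delta(p,t)\lesssim\err\quad(0\leq p\leq1),\qquad\Big|\sum_j\E\iota_j(T_p,A_t)-(1-t)N\Big|\lesssim\err\quad(\tfrac14\leq p\leq\tfrac34).\label{eq:mean}
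\end{align}
For nested sets $T_p\subseteq T_{p'}$ with $p,p'\in[\frac14,\frac34]$, (\ref{eq:mono}) and (\ref{eq:mean}) give
\begin{align}
\sum_j\E|\iota_j(T_p,A_t)-\iota_j(T_{p'},A_t)|\lesssim\err.\label{eq:stable}
\end{align}
Taking $p=\frac14$ and $p'=p^*$, we conclude that
\begin{align}
\sum_j\E\|\iota_j(T,A_t)\|\lesssim\err.\label{eq:bool}
\end{align}

\subsection{Each Source Symbol Points to One Channel Symbol}

Let $B_1,B_2,B_3$ be as in Lemma \ref{lem:three}, and put $g_j(B)=\I(\iota_j(T,B)\leq\frac12)$. Consider the overlap
\begin{align*}
O=\{j\notin T:g_j(B_1)=g_j(B_2)=1\},\qquad V=(O,u_O).
\end{align*}
Since $V$ specifies $|O|$ symbols of the uniform vector $u_{T^c}$, we have $H(V|u_T)\geq\E|O|$. Describing $O$ with $N$ bits and each $u_j$, $j\in O$, by its posterior, we get $H(V|u_T,x_{B_i})\lesssim\err$ for $i=1,2$ from (\ref{eq:bool}). By (\ref{eq:Delta}),
\begin{align*}
I(x_{B_1};x_{B_2}|u_T)=2\Delta(\tfrac14,\tfrac13)-\Delta(\tfrac14,\tfrac23)\lesssim\err.
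\end{align*}
Therefore
\begin{align*}
\E|O|\leq H(V|u_T)\leq H(V|u_T,x_{B_1})+H(V|u_T,x_{B_2})+I(x_{B_1};x_{B_2}|u_T)\lesssim\err.
\end{align*}

Let $\Gamma_j=g_j(B_1)+g_j(B_2)+g_j(B_3)$. As $g_j$ does not depend on whether $j\in T$, the last bound gives $\sum_j\E(\Gamma_j-1)^+\lesssim\err$. By (\ref{eq:mean}) and (\ref{eq:bool}), also $|\sum_j\E(\Gamma_j-1)|\lesssim\err$. Hence
\begin{align*}
\sum_j\E(\Gamma_j-1)^2\leq2\sum_j\E|\Gamma_j-1|\lesssim\err.
\end{align*}
Apply Lemma \ref{lem:three} to $g_j$ for each fixed $(j,u,T)$. With (\ref{eq:bool}), this gives indices $q_j(u,T)$ such that, for a $\frac13$-random set $B$,
\begin{align*}
\sum_j\E|\iota_j(T,B)-\I(q_j(u,T)\notin B)|\lesssim\err.
\end{align*}
Let $T'$ be an independent copy of $T$. Comparing both sets with $T\cup T'$ in (\ref{eq:stable}), we may replace $q_j(u,T)$ by $q_j(u,T')$. Fixing a suitable value of $T'$, we obtain a map $\pi_0:[N]\to[N]$, depending only on $u$, with
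\begin{align}
\sum_j\E|\iota_j(T,B)-\I(\pi_0(j)\notin B)|\lesssim\err.\label{eq:pointB}
\end{align}

From now on $B$ is a uniformly random subset of $A$, and so is $\frac13$-random. By (\ref{eq:mono}) and (\ref{eq:pointB}),
\begin{align*}
\sum_j\E[\iota_j(T,A)\I(\pi_0(j)\in A)]=2\sum_j\E[\iota_j(T,A)\I(\pi_0(j)\in B)]\lesssim\err.
\end{align*}
Combining this with (\ref{eq:mean}), $\Pr(\pi_0(j)\notin A)=\frac13$, and (\ref{eq:mono}) gives
\begin{align}
\sum_j\E|\iota_j(T,A)-\I(\pi_0(j)\notin A)|\lesssim\err.\label{eq:pointA}
\end{align}

\subsection{Following the Pointers}

The map $\pi_0$ depends on $u$, so we need a way to follow it from $\omega$. For $j\notin T$, $a\in\Sigma$, and $q\in A$, define
\begin{align*}
e_\omega(j,a,q)=\E_B\big|-\log P(u_j=a|u_T,x_B)-\I(q\notin B)\big|.
\end{align*}
Let $\theta_\omega(j,a,q)=|\Sigma|^{-2e_\omega(j,a,q)}$ if $e_\omega(j,a,q)<\frac14$, and let it be $0$ otherwise. For each $(j,a)$, at most one $q$ has positive weight, because $\E_B|\I(q\in B)-\I(q'\in B)|=\frac12$ for $q\neq q'$. By Jensen's inequality, that weight is at most
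\begin{align*}
\E_B[P(u_j=a|u_T,x_B)\,|\,q\in B]\leq2\,\E_BP(u_j=a|u_T,x_B).
\end{align*}
Thus $\sum_{a,q}\theta_\omega(j,a,q)\leq2$. Since $\langle\theta_\omega\rangle\leq4e_\omega$, (\ref{eq:pointB}) gives
\begin{align}
\E\sum_{j\notin T:\,\pi_0(j)\in A}\langle\theta_\omega(j,u_j,\pi_0(j))\rangle\lesssim\err.\label{eq:theta}
\end{align}

For $q\notin A$, let $\theta'_\omega(j,a;q,b)=\theta_{\omega'}(j,a,q)$, where $\omega'$ is $\omega$ with the observation $x_q=b$ added. Set it to $0$ if $\omega'$ is impossible. Put $\alpha(q,b)=\sum_{j,a}\theta'_\omega(j,a;q,b)$. For fixed $u$ and $q$, every function $F$ satisfies
\begin{align*}
\E[\I(q\notin A)F(A\cup\{q\})]=\tfrac12\E[\I(q\in A)F(A)].
\end{align*}
Consequently,
\begin{align}
\E\sum_{q\notin A}\alpha(q,x_q)\leq N,\qquad\E\sum_{j\notin T:\,\pi_0(j)\notin A}\langle\theta'_\omega(j,u_j;\pi_0(j),x_{\pi_0(j)})\rangle\lesssim\err.\label{eq:thetaprime}
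\end{align}

We next show that $\pi_0$ is nearly a permutation. Given $\omega$, describe $u$ as follows. First describe $Q=\pi_0(T^c)\setminus A$ and $x_Q$. Then describe each $u_j$, $j\notin T$, using the distribution proportional to
\begin{align*}
\mu_j(a)=\sum_{q\in A}\theta_\omega(j,a,q)+\sum_{q\in Q}\theta'_\omega(j,a;q,x_q)+|\Sigma|^{-1}.
\end{align*}
Since $\E\sum_{j,a}\mu_j(a)\leq4N$, normalization costs at most $4N/L$ in total. By (\ref{eq:theta}) and (\ref{eq:thetaprime}),
\begin{align*}
\tfrac14N-\Delta(\tfrac14,\tfrac23)=H(u|\omega)\leq\E|Q|+C\err.
\end{align*}
With $n_q=|\pi_0^{-1}(q)|$, we have
\begin{align*}
\E|Q|=\frac13\E\sum_q(1-4^{-n_q})\leq\frac N4-\frac3{16}\E\sum_q(n_q-1)^+.
\end{align*}
Hence $\E\sum_q(n_q-1)^+\lesssim\err$. So there is a permutation $\pi$, depending only on $u$, whose expected Hamming distance from $\pi_0$ is $\lesssim\err$.

\subsection{Completion of the Proof of Lemma \ref{lem:matching}}

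Normalize first the columns and then the rows:
\begin{align*}
\beta(j,a)=\sum_{q,b}\frac{\theta'_\omega(j,a;q,b)}{\max\{1,\alpha(q,b)\}},\qquad K_\omega(j,a;q,b)=\frac{\theta'_\omega(j,a;q,b)}{\max\{1,\alpha(q,b)\}\max\{1,\beta(j,a)\}}.
\end{align*}
The row and column sums of $K_\omega$ are at most $1$, and $\sum_{j,a}\beta(j,a)\leq N|\Sigma|$. Indices with $\pi(j)\neq\pi_0(j)$ contribute $\lesssim\err$ to $\sum_j\E\gamma_j$, so in the first two cases below we assume $q=\pi(j)=\pi_0(j)$.

If $j\notin T$ and $q\notin A$, then
\begin{align*}
\gamma_j\leq\langle\theta'_\omega(j,u_j;q,x_q)\rangle+\frac{\alpha(q,x_q)}L+(1-\iota_j(T,A))^++\log^+\frac{\beta(j,u_j)/|\Sigma|}{P(u_j|\omega)}.
\end{align*}
Summed over $j$, the first two terms have expectation $\lesssim\err$ by (\ref{eq:thetaprime}) and the injectivity of $\pi$. The third is handled by (\ref{eq:pointA}) and the fourth by (\ref{eq:ratio}).

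If $j\notin T$ and $q\in A$, then $\gamma_j\leq\iota_j(T,A)$, and (\ref{eq:pointA}) applies.

If $j\in T$ and $q\notin A$, let $\omega-j$ be $\omega$ with the observation of $u_j$ removed. Put $\nu(q,b)=\sum_{i\in T}K_{\omega-i}(i,u_i;q,b)$, so that $\sum_{q,b}\nu(q,b)\leq N$. Then
\begin{align*}
\gamma_j\leq\langle K_{\omega-j}(j,u_j;q,x_q)\rangle+\log^+\frac{\nu(q,x_q)}{P(x_q|\omega)}.
\end{align*}
The identity $\E[\I(j\in T)F(T\setminus\{j\})]=\frac13\E[\I(j\notin T)F(T)]$ reduces the first term to the first case. The second terms have total expectation at most $N/L$ by (\ref{eq:ratio}). This proves Lemma \ref{lem:matching}.

\section{Proof of Lemma \ref{lem:uncoded}}\label{app:uncoded}

Write $u=S^m_1$, $x=f(u)$, and $\Omega=(S^m_2,Z^m)$. Let $T$ and $J$ be the sets of disclosed and hashed source indices, and let $A$ be the set of disclosed channel indices. For a permutation $\pi$ and a cluster $\mathcal{C}$ of $G_\pi$, put
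\begin{align*}
v(\mathcal{C})=\begin{cases}0,&\mathcal{C}\cap(T\cup\pi^{-1}(A))\neq\emptyset,\\(1-\frac12|\mathcal{C}\cap J|)^+,&\text{otherwise.}\end{cases}
\end{align*}
Averaging over $T,J,A$ gives $\phi(|\mathcal{C}|)$, so $\Psi(\pi)=\E\sum_{\mathcal{C}}v(\mathcal{C})$.

If $x_{\pi(j)}=u_j$ for all $j$, the observed sums leave one free symbol in each cluster, and each hash removes at most half a unit of entropy. Hence $H(u|\Omega)\geq\Psi(\pi)$, which proves the lower bound. For the upper bound we show that every bijection satisfies
\begin{align}
H(u|\Omega)\leq\max_\pi\Psi(\pi)+CN/L.\label{eq:goal}
\end{align}
Multiplication by $2L/m$ then converts this to bits per source sample.

\subsection{Isolating the Defect}

Generate the open edges as follows. Give every source index and every channel index $d$ slots, each switched on independently with probability $\sqrt\zeta$. Assign to each edge a slot of its own at each endpoint. An edge of probability $p$ is open if both of its slots are on and an independent coin of bias $p/\zeta$ succeeds. Let $E_1$ and $E_2$ be the sets of source and channel indices that have a slot switched on. They are independent $\eta$-random sets with $\eta\leq d\sqrt\zeta\leq\eta_0$, and they contain the endpoints of all open edges. We take $\eta_0\leq\frac1{10}$.

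Apply Lemma \ref{lem:matching} with this $\eta$, and form the clusters with the permutation $\pi$ that it provides. Let $\Theta$ consist of $T,J,A,E_1,E_2$ and the open edges, and let $M=(M_j)_{j=1}^N$. Put
\begin{align*}
E=E_1\cup\pi^{-1}(E_2),\qquad E'=\pi(E),\qquad\xi=(E,E',u_E,x_{E'}).
\end{align*}
The set $E$ is a union of clusters, and each index outside $E$ is a cluster by itself. Disclosing $u_{E_1}$ and $x_{E_2}$ makes all sums redundant and turns $\Omega$ into $\Omega_{p^+,r^+,t^+}$. Moreover,
\begin{align*}
(1-p^+-r^+/2)(1-t^+)N=(1-\eta)^2\phi(1)N=\E\sum_{\mathcal{C}\not\subseteq E}v(\mathcal{C}).
\end{align*}
Therefore
\begin{align}
H(u|\Omega)\leq\E\sum_{\mathcal{C}\not\subseteq E}v(\mathcal{C})-D^++H(\xi|\Omega,\Theta).\label{eq:split}
\end{align}

Let $u'$ be a conditionally independent copy of $u$ given $(\Omega,\Theta)$. The triple $(u',\Omega,\Theta)$ carries the same information as $(u',\Theta,M)$. Hence
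\begin{align}
H(\xi|\Omega,\Theta)=H(\xi|u',\Theta)-I(\xi;M|u',\Theta).\label{eq:replica}
\end{align}
Given $(u',\Theta)$, the matrices are independent and uniform. Given $\xi$ as well, each $M_j$ with $j\in E\cap J$ is known to annihilate $u_j-u'_j$. It follows that
\begin{align}
I(\xi;M|u',\Theta)\geq\tfrac12\E|\{j\in E\cap J:u_j\neq u'_j\}|.\label{eq:saving}
\end{align}

\subsection{Guessing the Clusters}

We bound $H(\xi|u',\Theta)$ by means of a randomized guesser that knows $(u',\Theta)$ and receives $O(N)$ bits of advice. Such a guesser knows $\omega$ and all observed sums. If, with the right advice, it outputs $\xi$ with probability at least $|\Sigma|^{-c}$, where $c$ depends on the realization, then Gibbs' inequality gives $H(\xi|u',\Theta)\leq\E c+CN/L$.

Form a graph on the source indices in $E$ and the channel indices in $E'$, using the open edges and the \emph{links} $(j,\pi(j))$. Call $j\in E$ \emph{special} if $j\in T$, $\pi(j)\in A$, or $\gamma_j=1$. Delete the links of special indices and declare both of their ends \emph{seeds}. In each cluster $\mathcal{C}\subseteq E$ that has no special index, declare one source index $j$ a seed, choosing one with $u_j=u'_j$ if possible. Call such a cluster \emph{loose} if this is not possible. Every node is now connected to a seed. Fix a spanning forest rooted at the seeds.

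The advice specifies $E$, $E'$, the seeds, and the nodes from which a link leads to a child. It also gives each seed one of three instructions: copy the value from $u'$ or $f(u')$, draw it from its posterior given $\omega$, or draw it uniformly. The guesser assigns the seeds and propagates values along open edges by using the sums. When it has assigned a node marked as the start of a link, it draws the index and the value of the other end from the corresponding row or column of $K_\omega$.

Measure the cost of a draw by $-\log$ of the probability that it is correct. With the best instructions, the two seeds of a special index $j$ cost at most $2\gamma_j$ together. A link of the forest costs $\gamma_j$. The seed of a loose cluster costs $1$, and all other seeds cost nothing. Thus we may take
\begin{align*}
c=2\sum_{j\in E}\gamma_j+\#\{\text{loose clusters}\}.
\end{align*}
A loose cluster avoids $T\cup\pi^{-1}(A)$, and all of its hashed indices are counted in (\ref{eq:saving}). Its net contribution to (\ref{eq:replica}) is therefore at most $1-\frac12|\mathcal{C}\cap J|\leq v(\mathcal{C})$. Also, $\gamma_j$ is a function of $(u,T,A)$, given which $j\in E$ has probability at most $2\eta$. By Lemma \ref{lem:matching},
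\begin{align*}
H(\xi|\Omega,\Theta)\leq\E\sum_{\mathcal{C}\subseteq E}v(\mathcal{C})+C_1\eta D^++CN/L
\end{align*}
for an absolute constant $C_1$. Since $\pi$ depends only on $u$, it is independent of $\Theta$. Substitution into (\ref{eq:split}) gives
\begin{align*}
H(u|\Omega)\leq\E\Psi(\pi)-(1-C_1\eta)D^++CN/L.
\end{align*}
Choosing $\eta_0\leq1/C_1$ proves (\ref{eq:goal}).

\section{Proof of Lemma \ref{lem:reduction}}\label{app:reduction}

Take $w_1,\dots,w_k$, $\mathcal{D}$, and $\lambda$ from Proposition \ref{prop:al}.

\subsection{From Words to Programs}

A \emph{color} is an element $c=(b,\chi)$ of $\mathcal{D}\times\{1,2,3\}^k$. A \emph{configuration} interprets the generators as permutations of $[m]$ and chooses a function $z_c:[m]\to\{0,1\}$ for each color. We use programs in the style of Barrington \cite{Bar89}. They act on the states $(y,a)\in[m]\times\{1,2,3\}$, where $a$ is called the \emph{track}, and they are sequences of gates of three kinds:
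\begin{enumerate}
\item a fixed permutation of the tracks;
\item a generator or its inverse, applied to $y$ on one specified track;
\item the gate $\tau^c_{aa'}$, which exchanges tracks $a$ and $a'$ at the points $y$ with $z_c(y)=1$.
\end{enumerate}
Our programs are the following, where $c=(b,\chi)$ ranges over the colors and $i\in[k]$.
\begin{itemize}
\item[(P1)] Exchange tracks 1 and 2, and then apply $\tau^c_{12}$ for every $c$.
\item[(P2)] For $b_i=1$: apply $\tau^c_{12}$, then $w_i$ on track 1, then $\tau^c_{12}$, then $w_i^{-1}$ on track 1.
\item[(P3)] For $b_i=0$: apply $\tau^c_{12}$, then $w_i$ on all tracks, then $\tau^c_{23}$, then $w_i^{-1}$ on all tracks, and repeat this sequence once.
\end{itemize}

Suppose that all programs fix the three states at $y$. By (P1), $z_c(y)=1$ for some $c=(b,\chi)$. If $b_i=1$, then (P2) sends $(y,1)$ to $(w_i^{-1}y,1)$, so $w_iy=y$. If $b_i=0$, then (P3) forces $z_c(w_iy)=0$, because the square of a 3-cycle is not the identity. So $w_iy\neq y$. Hence $y$ is accepted.

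Conversely, suppose that every point is accepted. Choose $\chi_i:[m]\to\{1,2,3\}$ with $\chi_i(w_iy)\neq\chi_i(y)$ whenever $w_iy\neq y$. Give $y$ the color formed by $(\I(w_iy=y))_i$ and $(\chi_i(y))_i$, and let $z_c$ be the indicator of color $c$. Then (P1) is the identity. So is (P2), because $w_i$ fixes the support of $z_c$ pointwise. So is (P3), because $z_c(y)z_c(w_iy)=0$ for all $y$.

List each program three times, and pad with identity gates to a common length $\ell/2\geq2$. Let $P$ be the length of the list. Let $\mathrm{fix}$ be the number of pairs consisting of a listed program and a state that it fixes. If $\mathcal{M}$ halts, some configuration has $\mathrm{fix}=3Pm$. Otherwise every configuration has $\mathrm{fix}\leq(3P-\lambda)m$.

\subsection{From Programs to Graphs}

For every listed program, gate, and track, create an \emph{entry port} and an \emph{exit port}, and join them by a blue \emph{port edge}. Join the exit port by a red port edge to the entry port of the cyclically next gate. This edge stays on the same track, except that after a gate of the first kind it follows the permutation of that gate.

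Distribute the ports into blocks, one for each generator, one for each color, and a block $0$. Empty blocks are discarded.
\begin{itemize}
\item For a gate $g$ on track $a$, the entry port of track $a$ goes to block $g$.
\item For a gate $g^{-1}$ on track $a$, the exit port of track $a$ goes to block $g$.
\item For a gate $\tau^c_{aa'}$, the four ports of tracks $a,a'$ go to block $c$, and the two entry ports are called \emph{twins}.
\item All remaining ports go to block $0$.
\end{itemize}

Turn each block into a tree whose leaves are its ports. Join each port that is not a twin to a root by a path of its own, called a \emph{leg}. In a color block, give the root two further neighbors, and join the two members of each pair of twins to these two vertices by legs of equal length. Apart from these equalities, let all leg lengths in all blocks be distinct and greater than $2\ell$. Because the programs were listed three times, the root and its two additional neighbors have degree at least three. The trees are therefore pairwise nonisomorphic. A color tree has exactly one nontrivial automorphism, which exchanges all twins and fixes the other ports. The other trees have none.

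Let $\mathcal{F}$ be the resulting forest, with $n$ vertices. Let $G_1$ be $\mathcal{F}$ together with the red port edges, and let $G_2$ be $\mathcal{F}$ together with the blue port edges. Give tree edges probability $\zeta$ and port edges probability $\zeta^2$.

An automorphism $\pi$ of $\mathcal{F}^m$ consists of a permutation $\sigma_\beta$ of $[m]$ for each block $\beta$, and a bit $z_c(y)$ saying whether the twins are exchanged in copy $y$ of color tree $c$. Interpret the generator $g$ as $\sigma_0^{-1}\sigma_g$. Every configuration arises in this way.

In $G_\pi$ the port edges form disjoint alternating cycles. Suppose that an entry port lies in copy $y$ of block $\beta$, and that the exit port of the same gate and track belongs to block $\beta'$. The blue edge from this entry port leads to copy $\sigma_{\beta'}^{-1}\sigma_\beta y$. It changes track exactly when the port is a twin in a color block $c$ with $z_c(y)=1$. Thus a blue edge followed by a red edge executes one gate. All cycle lengths are multiples of $\ell$, and the number of cycles of length $\ell$ equals $\mathrm{fix}$.

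\subsection{Expansion of $\Psi$}

Now let $\pi$ be any permutation. For a set $F$ of edges of $G_\pi$, let $\psi(F)$ be the sum of $\phi(|\mathcal{C}|)$ over the components of $([N],F)$. Let $\|F\|$ count tree edges once and port edges twice. By M\"obius inversion,
\begin{align}
\Psi(\pi)=\sum_F\zeta^{\|F\|}\hat\psi(F),\qquad\hat\psi(F)=\sum_{F'\subseteq F}(-1)^{|F\setminus F'|}\psi(F').\label{eq:expand}
\end{align}
If $F$ is disconnected, then $\hat\psi(F)=0$. If $F$ is connected with $s\geq1$ edges, then $\hat\psi(F)$ depends only on the isomorphism type of $F$, and $|\hat\psi(F)|\leq2^s(s+1)$. At most $(2n)^{2s}$ such sets contain a given vertex, since each is traced by a walk of length $2s$. Hence the terms with $\|F\|\geq r$ that contain a given vertex have total absolute value $O(\zeta^r)$. Here and below, the implied constants and the required smallness of $\zeta$ are computable from $n$ and $\ell$, and they do not depend on $m$.

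For a path and for a cycle with $s\geq2$ edges, direct calculation gives, respectively,
\begin{align*}
\hat\psi=\phi(s+1)-2\phi(s)+\phi(s-1),\qquad\hat\psi=s\phi(s-1)-(s-1)\phi(s).
\end{align*}
The value for the cycle exceeds $s$ times the value for the path by
\begin{align*}
c_s=(s+1)\phi(s)-s\phi(s+1)>0.
\end{align*}

We first show that $\Psi$ is maximized by an automorphism of $\mathcal{F}^m$. Among the terms with $\|F\|\leq2$, only those formed by a red and a blue tree edge that meet depend on $\pi$. Their sum is
\begin{align*}
\zeta^2\Big[(\phi(3)-2\phi(2)+\phi(1))\sum_j\deg(j)\deg(\pi(j))+c_2\,\#\{\text{parallel red-blue pairs of tree edges}\}\Big],
\end{align*}
where degrees are taken in $\mathcal{F}^m$. Both coefficients are positive, and automorphisms maximize both counts (the first by the Cauchy-Schwarz inequality). If $s$ red tree edges have no parallel blue tree edge, this sum is at least $c_2\zeta^2s$ below its maximum.

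In that case there are also exactly $s$ unpaired blue tree edges. A tree of $\mathcal{F}^m$ that meets none of these $2s$ edges is mapped isomorphically onto a tree. So $\pi$ can be turned into an automorphism by changing it on at most $4ns$ vertices. This changes the terms with $\|F\|\geq3$ by $O(\zeta^3s)$. For small $\zeta$ the change therefore does not decrease $\Psi$.

Finally, let $\pi$ be an automorphism, and consider a connected set $F$ with $\|F\|\leq2\ell$. If $F$ has no port edge, it lies in the doubled forest, which does not depend on $\pi$. Otherwise, since the legs are longer than $2\ell$, it lies within one alternating cycle and the legs attached to it. For every $s<\ell$, the number of paths of $s$ port edges equals the number of ports. So the sets with fewer than $\ell$ port edges contribute an amount that is proportional to $m$ and independent of $\pi$. A set with $\ell$ port edges is a path or a cycle, and each cycle of length $\ell$ takes the place of $\ell$ paths. Consequently,
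\begin{align*}
\big|\Psi(\pi)-m\,a(\zeta)-c_\ell\zeta^{2\ell}\,\mathrm{fix}\big|\leq C_2m\zeta^{2\ell+1},
\end{align*}
where $C_2$ is a computable integer and $a$ is a polynomial with rational coefficients. The polynomial can be computed from (\ref{eq:expand}) with $m=1$ and $\pi$ the identity. Set
\begin{align*}
\psi_1&=a(\zeta)+3Pc_\ell\zeta^{2\ell}-C_2\zeta^{2\ell+1},\\
\psi_0&=a(\zeta)+(3P-\lambda)c_\ell\zeta^{2\ell}+C_2\zeta^{2\ell+1}.
\end{align*}
Choose a rational $\zeta>0$ that is small enough for the estimates above and satisfies $n\sqrt\zeta\leq\eta_0$ and $2C_2\zeta<\lambda c_\ell$. Then $\psi_0<\psi_1$. We have $\Psi^*\geq\psi_1$ if $\mathcal{M}$ halts, and $\Psi^*\leq\psi_0$ otherwise. This proves Lemma \ref{lem:reduction}.

\end{document}
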